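# On the Baire property at a prescribed projective level, without large cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We combine Shelah's amalgamation with a coding that is invisible below a prescribed projective level. For each $n\ge3$ we obtain a generic extension of $L$, preserving $\omega_1$, for each of the following two statements:

1. every $\mathbf\Delta^1_n$ set has the Baire property, and some $\mathbf\Sigma^1_n$ set is a Bernstein set;
2. every $\mathbf\Sigma^1_n$ set has the Baire property, and the reals have a good $\mathbf\Delta^1_{n+1}$ wellordering.

Thus, if ZFC is consistent, the hierarchy of the Baire property for projective sets is strict at every step from $\mathbf\Delta^1_2$ on. No large cardinal is used.

MSC 03E15, 03E35 (Primary), 03E45 (Secondary).

# I. Introduction and preliminaries

## 1. The main results

Let $\mathrm{BP}(K)$ say that every set of reals in the class $K$ has the Baire property. These statements form a chain
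$$\mathrm{BP}(\mathbf\Delta^1_2)\Leftarrow\mathrm{BP}(\mathbf\Sigma^1_2)\Leftarrow\mathrm{BP}(\mathbf\Delta^1_3)\Leftarrow\mathrm{BP}(\mathbf\Sigma^1_3)\Leftarrow\mathrm{BP}(\mathbf\Delta^1_4)\Leftarrow\cdots\tag{$*$}$$
By Shelah [18], none of them has large cardinal strength. Our problem is whether they can also be *separated* from one another without large cardinals. The chain has two kinds of steps, and each kind gets its own theorem. Recall that a *Bernstein set* is a set which, together with its complement, meets every perfect set.

**Theorem 1.1** (1st main theorem). *Let $n\ge3$. There is a generic extension of $L$ in which $\omega_1=\omega_1^L$, $\mathrm{BP}(\mathbf\Delta^1_n)$ holds, and there is a $\mathbf\Sigma^1_n$ Bernstein set.*

**Theorem 1.2** (2nd main theorem). *Let $n\ge3$. There is a generic extension of $L$ in which $\omega_1=\omega_1^L$, $\mathrm{BP}(\mathbf\Sigma^1_n)$ holds, and there is a good $\mathbf\Delta^1_{n+1}$ wellordering of the reals.*

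Here *good* means that the order type is $\omega_1$ and the relation "$z$ enumerates the predecessors of $y$" is $\mathbf\Delta^1_{n+1}$ too. Neither a Bernstein set nor a wellordering of the reals has the Baire property. The first two steps of $(*)$ are known to be strict (Sections 2 and 3), so we get the following.

**Corollary 1.3.** *If ZFC is consistent, then no implication in $(*)$ can be reversed in ZFC.* ∎

For $\mathbf\Delta^1_n$ sets, the Baire property implies Sacks, Miller and Silver measurability. To see this, pull the set back along the natural parametrization of a given tree, and use the fact that a set comeager in an open set contains the body of a tree of each kind. A Bernstein set has none of these properties.

**Corollary 1.4.** *If ZFC is consistent and $n\ge3$, then for each of Sacks, Miller and Silver measurability, the property for $\mathbf\Delta^1_n$ sets does not imply the property for $\mathbf\Sigma^1_n$ sets.* ∎

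## 2. Comments on Theorem 1.1

Solovay [19] obtained the Baire property for all projective sets from an inaccessible cardinal, and Shelah [18] eliminated the inaccessible. At the second level, $\mathrm{BP}(\mathbf\Delta^1_2)$ says that there is a Cohen real over each $L[x]$, while $\mathrm{BP}(\mathbf\Sigma^1_2)$ says that there are comeager many; see [11]. The Cohen model separates the two. The third level was studied in detail by Fischer, Friedman and Khomskii [2], who also have partial results on $\mathbf\Delta^1_4$ sets.

Separations at arbitrary levels have been reached with the help of Woodin cardinals, as in Judah and Spinas [15]. It is stressed in [2] that the questions become harder once such assumptions are dropped. We know of no earlier separation of $\mathrm{BP}(\mathbf\Delta^1_n)$ from $\mathrm{BP}(\mathbf\Sigma^1_n)$, for any $n\ge4$, from the consistency of ZFC alone.

The bound $n\ge3$ is exact. By Brendle and Löwe [1], Sacks measurability of $\mathbf\Delta^1_2$ sets implies that of $\mathbf\Sigma^1_2$ sets.

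## 3. Comments on Theorem 1.2

Harrington [8] built a model of Martin's axiom and $\neg$CH with a $\mathbf\Delta^1_3$ wellordering. It separates $\mathrm{BP}(\mathbf\Sigma^1_2)$ from $\mathrm{BP}(\mathbf\Delta^1_3)$. Regularity of $\mathbf\Sigma^1_n$ sets together with a wellordering at level $n+1$ was obtained by Friedman [3] for $n=3$ from a Mahlo cardinal. For all $n$ it was obtained by Friedman and Schindler [4] from strong cardinals, and recently, with uniformization added, by Hoffelner and Müller [10] from Woodin cardinals.

Those models also have Lebesgue measurability, which needs an inaccessible from $\mathbf\Sigma^1_3$ on [18]. Theorem 1.2 shows that the category half needs nothing beyond ZFC. It does not address Friedman's problem [3, p. 209], which includes measure: our models satisfy $\omega_1=\omega_1^L$ and so contain nonmeasurable $\mathbf\Sigma^1_3$ sets.

## 4. The ideas involved

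The guiding idea comes from Kanovei and Lyubetsky [16], who in turn develop Harrington's method [7]. Their generic objects are arranged in a tree and are of two kinds. The *even* ones carry definable information, and the *odd* ones imitate them. Their Odd-Expansion property says that a witness to a formula of low complexity can always be found by adding odd objects only.

We use this principle to resolve a conflict. Shelah's proof of the Baire property copies a forcing over a Cohen subalgebra. If the forcing codes a real, then the copy codes a different real, and this ruins any definition based on the coding. We arrange that the copied codes are imitations, which formulas of low complexity cannot tell from genuine codes. Theorem 15.2 is our counterpart of the Odd-Expansion property. As in the second main theorem of [16], the digits of a real are recorded by the presence or absence of generic objects.

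Jensen forcing, the tool of [16], is not available inside Shelah's class of forcings, so the implementation is different. It borrows the following.

- The coding is a variant of the almost disjoint forcing of Jensen and Solovay [13].
- The ground forcing is a variant of the usual forcing for a Kurepa tree [12].
- Raising complexity by alternating quantifiers over a coding predicate appears in Hoffelner [9], and in model theory in Marker [17].
- Amalgamation and coding were combined, for another purpose, by Friedman and Schrittesser [5].
- Choosing a ccc forcing by a countably closed preparatory forcing is a known device; see, e.g., [6].

## 5. The structure of the paper

Chapter II defines a ground model $V$ with no new reals and a forest of generic subsets of $\omega_1$, called *nodes*. Chapter III studies sweet forcings that code countably many nodes by reals. Chapter IV defines the final forcing and shows that its extension has a projective coding predicate. Chapter V shows that this predicate is concealed from lower levels. The main theorems are proved in Chapter VI.

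Both theorems are treated together. **We fix $n\ge3$ and put**
$$h=n-3\ \text{ in Case 1 (Theorem 1.1)},\qquad h=n-2\ \text{ in Case 2 (Theorem 1.2)}.$$

## 6. Sweetness prerequisites

Reals are elements of $2^\omega$, and stronger conditions are smaller. A *sweetness model* is a triple $\mathfrak s=(P,D,\langle E_k\rangle_{k<\omega})$, where $D$ is dense in the forcing $P$ and the following hold.

- **(S1)** Each $E_k$ is an equivalence relation on $D$ with countably many classes, all of them directed, and $E_{k+1}\subseteq E_k$.
- **(S2)** If $p_i\mathrel{E_i}p_\omega$ for all $i<\omega$, then each set $\{p_i:k\le i\le\omega\}$ has a lower bound in the $E_k$-class of $p_\omega$.
- **(S3)** If $q\le p$ belong to $D$ and $k<\omega$, then there is $l$ such that every $p'\mathrel{E_l}p$ has an extension $q'\mathrel{E_k}q$.

Such a $P$ is called *sweet*. It is $\sigma$-centered by (S1). Countable forcings are sweet, and so is the disjoint sum of two sweet forcings.

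Suppose that a complete Boolean algebra $B_0$ is completely embedded in the completions of $P_1$ and $P_2$. The *amalgam* $P_1\times_{B_0}P_2$ consists of the pairs whose projections to $B_0$ are compatible. Both factors embed completely in it, and the two embeddings agree on $B_0$.

The universal meager forcing UM is a Borel poset whose generic filter is determined by a real. It makes the union of all meager Borel sets of the ground model meager.

**Theorem 6.1** (Shelah [18, §7]; see also [14]). *There is a partial order $\preceq$ on sweetness models such that $\mathfrak s\preceq\mathfrak s'$ implies that $P$ is a complete subforcing of $P'$, and the following hold.*

(a) *The union of an increasing $\omega$-sequence of sweetness models is a sweetness model extending each term.*

(b) *Each $\mathfrak s$ has an extension whose forcing is equivalent, over $P$, to $P*\mathrm{UM}$.*

(c) *If $\mathfrak s_1,\mathfrak s_2$ are sweetness models and $B_0$ is as above, then $\mathfrak s_1$ has an extension whose forcing is equivalent, over $P_1$, to $P_1\times_{B_0}P_2$.*

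We also use Shoenfield absoluteness and the equality of $\Sigma^1_{k+1}$ with $\Sigma_k$ over HC, the hereditarily countable sets, for $k\ge1$ [12].

# II. The ground model

This chapter adds a forest of subsets of $\omega_1$, together with tests by which its members can be recognized. The tests do not help to construct any member.

## 7. Nodes and tests

We start in $L$. Let $J$ be the following forest.

- There are $\omega_1$ *roots*. They are *ordinary* nodes of height $h$.
- Each ordinary node of height $t>0$ has $\omega_1$ ordinary children of height $t-1$.
- For each $k<\omega$ and $e<2$, each root has $\omega_1$ *digit* children of kind $(k,e)$. Digit nodes have no children.

A set of nodes is *initial* if it is closed under taking parents. Let $R_m$, $m<\omega$, list these binary relations: equality; equality restricted to roots; "$j'$ is an ordinary child of $j$"; and, for each $k,e$, "$j'$ is a digit child of $j$ of kind $(k,e)$".

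Let $\Pi$ be the group of permutations of $J$ preserving all $R_m$. If $v_0\subseteq v$ are countable initial sets and $w$ is countable, then some $\pi\in\Pi$ fixes $v_0$ pointwise and moves $v\setminus v_0$ off $v\cup w$.

A condition $s$ of the forcing $\mathbb S$ consists of:

- an ordinal $\delta<\omega_1$ and a countable set $v\subseteq J$;
- strings $b_j\in2^\delta$ for $j\in v$;
- for each $\gamma\le\delta$, a countable set $T_\gamma\subseteq\omega\times2^\gamma\times2^\gamma$.

We put $s'\le s$ if $\delta\le\delta'$, $v\subseteq v'$, $b_j\subseteq b'_j$ for $j\in v$, $T'_\gamma=T_\gamma$ for $\gamma\le\delta$, and
$$(m,\,b'_j{\restriction}\gamma,\,b'_{j'}{\restriction}\gamma)\in T'_\gamma\quad\text{whenever }\ \delta<\gamma\le\delta',\ \ j,j'\in v,\ \ R_m(j,j').$$

The forcing is countably closed. Indeed, take unions along a descending sequence. If the supremum $\delta$ of the lengths is not attained, let $T_\delta$ consist exactly of the triples $(m,b_j,b_{j'})$ with $j,j'$ in the union of the sets $v$ and $R_m(j,j')$. We call this the *minimal* lower bound.

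Let $V$ be an $\mathbb S$-generic extension of $L$. It has no new countable sequences of ordinals, and it satisfies CH. The generic filter gives $\mathbb T=\langle T_\gamma\rangle_{\gamma<\omega_1}$ and pairwise distinct $\beta_j\in2^{\omega_1}$, $j\in J$. A pair $(b,b')$ of elements of $2^{\omega_1}$ *passes test $m$* if $(m,b{\restriction}\gamma,b'{\restriction}\gamma)\in T_\gamma$ for all sufficiently large $\gamma<\omega_1$.

**Lemma 7.1** (in $V$). *A pair passes test $m$ iff it equals $(\beta_j,\beta_{j'})$ for some $j,j'$ with $R_m(j,j')$.*

*Proof.* Pairs of this form pass by the definition of the order. Suppose that $s_0$ forces $(\dot b,\dot b')$ to pass the test from $\gamma_0$ on and not to be of this form.

Build $s_0\ge s_1\ge\cdots$ with strictly increasing lengths $\delta_k$, where $\delta_1>\gamma_0$, so that $s_{k+1}$ decides $\dot b{\restriction}\delta_k$ and $\dot b'{\restriction}\delta_k$. Arrange also that for each $R_m$-pair $(j,j')$ occurring in the construction, some $s_k$ forces $(\dot b,\dot b')$ to differ from $(\dot\beta_j,\dot\beta_{j'})$ below $\delta_k$. The minimal lower bound forces the test to fail at $\sup_k\delta_k$, a contradiction. ∎

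**From now on we identify $j$ with $\beta_j$.** By Lemma 7.1, the set of nodes and its forest structure are definable in $V$ from $\mathbb T$.

For a countable initial set $u$, put $N_u=L[\mathbb T,\vec u]$, where $\vec u$ is any enumeration of $u$ in $V$ of countable length. Two enumerations differ by a constructible reindexing, so the choice does not matter. Each $N_u$ is a model of ZFC closed under countable sequences in $V$.

## 8. The twin lemma

**Lemma 8.1** (the twin lemma, in $V$). *Let $u_0$ be a countable initial set, $\varphi$ a formula with parameters in $N_{u_0}$, and $w$ a countable set of nodes. If some countable initial $u\supseteq u_0$ satisfies $\varphi(u)$, then there is such a $u$ with $(u\setminus u_0)\cap w=\varnothing$.*

*Proof.* View $u_0,u,w$ as sets of indices; they belong to $L$. We may assume that the parameters are ordinals, $\mathbb T$ and $\langle\beta_j\rangle_{j\in u_0}$. Let $s$ in the generic filter force $\varphi(\{\dot\beta_j:j\in u\})$.

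Take any $s'\le s$, and enlarge its set $v'$ to an initial set including $u$. Choose $\pi\in\Pi$ which fixes $u_0$ pointwise and moves $v'\setminus u_0$ off $v'\cup w$. Reindexing by $\pi$ is an automorphism of $\mathbb S$ that fixes the names of the parameters.

The conditions $s'$ and $\pi s'$ have the same length and the same sets $T_\gamma$, and they agree on their common indices. Their union therefore extends both, and it forces $\varphi(\{\dot\beta_j:j\in\pi[u]\})$. So conditions providing a set as required are dense below $s$. ∎

**Corollary 8.2.** *If a node $j$ is not in a countable initial set $u_0$, then $j\notin N_{u_0}$.*

*Proof.* Otherwise apply the lemma to the formula "$j\in u$" and $w=\{j\}$. ∎

# III. Sweet spaces and frames

We present sweet forcings by ideals of Borel sets. This makes it possible to say that a part of a forcing does not depend on a given node. **The universe in this chapter is $V$.** Borel sets and maps are identified with their codes, all of which lie in $L$.

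## 9. Three operations on ideals

A *space* is a set $X=2^\delta$, $\delta<\omega_1$, with a proper $\sigma$-ideal $I_X$ of Borel sets such that $B(X)=\mathrm{Borel}(X)/I_X$ is ccc. The words *null*, *positive* and *a.e.* refer to $I_X$. We identify $2^\delta\times2^{\delta'}$ with $2^{\delta+\delta'}$.

Forcing with $B(X)$ adds a generic point $g\in X$, and each real of the extension is $f(g)$ for some Borel $f$. Conversely, suppose that the digits of a name $\dot g$ generate the completion of a ccc forcing. Then the *ideal of $\dot g$*, namely $\{C:\ \Vdash\dot g\notin C\}$, defines a space whose algebra is that completion.

A *morphism* is a Borel map $\pi:X\to Y$ between spaces such that $C\in I_Y\Leftrightarrow\pi^{-1}C\in I_X$. It induces a complete embedding of $B(Y)$ in $B(X)$. We let $\operatorname{pr}(A)\in B(Y)$ be the projection of $A\subseteq X$. For Borel $A\subseteq X$, put
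$$I_X{\restriction}A=\{C:C\cap A\in I_X\}.$$

**Definition 9.1.** A *sweet space* is a space $X$ together with a sweetness model in $H(\omega_2)$ and a dense embedding of its forcing in $B(X)\setminus\{0\}$. We write $X'\le X$ if $\delta\le\delta'$, the restriction map $X'\to X$ is a morphism, the sweetness model of $X'$ extends that of $X$, and the dense embeddings commute with the induced embedding of $B(X)$ in $B(X')$.

Sets and functions on $X$ are lifted to $X'$ without change of notation.

**Lemma 9.2.** *Let $N$ be a model of the form $N_v$.*

(a) *A sequence $X_0\ge X_1\ge\cdots$ of sweet spaces has a lower bound $X$ in which the positive sets of the spaces $X_k$ are dense. If $A\subseteq X_0$ and $I_{X_k}{\restriction}A\in N$ for all $k$, then $I_X{\restriction}A\in N$.*

(b) *A sweet space $X$ has an extension $X'$ which represents $B(X)*\mathrm{UM}$. If $I_X{\restriction}A\in N$, then $I_{X'}{\restriction}A\in N$.*

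(c) *Let $X_1,X_2$ be sweet spaces and $\pi_i:X_i\to Y$ morphisms. There is $X\le X_1$ with underlying set $X_1\times X_2$ such that:*

- *the second coordinate map is a morphism;*
- *$\pi_1(g_1)=\pi_2(g_2)$ a.e.;*
- *$A_1\times A_2$ is positive iff $\operatorname{pr}(A_1)\wedge\operatorname{pr}(A_2)\ne0$;*
- *if $I_{X_i}{\restriction}A_i\in N$ for $i=1,2$, then $I_X{\restriction}(A_1\times A_2)\in N$.*

*In each case the new sweet space can be found in any model $N_w$ containing the given ones.*

*Proof.* Apply Theorem 6.1 inside $N_w$. Sweetness is absolute between $N_w$ and $V$, because $N_w$ is closed under countable sequences. By CH, using nice names, all the forcings have size at most $\omega_1$. Take the ideal of the natural generic point: the union of the given points in (a), the given point followed by the UM real in (b), and the pair of points in (c). In each case this point generates the completion.

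It remains to check the claims about $N$. The forcing relation for Borel statements about a name is absolute between transitive models containing the poset and the name. So it suffices to see that the part of the forcing below $A$, or below $A_1\times A_2$, has a presentation in $N$.

In (a), use the positive subsets of $A$ in the spaces $X_k$. The sequence of restricted ideals belongs to $N$.

In (b), use pairs consisting of a positive subset of $A$ and a Borel function into UM. Their order is defined from $I_X{\restriction}A$.

In (c), use pairs of Borel sets $C_i\subseteq A_i$. Such a pair is a condition iff there is no Borel $C\subseteq Y$ with
$$C_1\setminus\pi_1^{-1}C\in I_{X_1}\quad\text{and}\quad C_2\cap\pi_2^{-1}C\in I_{X_2}.$$
This condition, like the order, refers only to the restricted ideals. ∎

If $Y$ is a single point, (c) gives the *product* of $X_1$ and $X_2$.

## 10. The coding forcing

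Let $a_\alpha$ be the $\alpha$th real in the canonical wellordering of $L$. A set $d\subseteq2^{<\omega}$, viewed as a real, *codes* the function $b_d\in2^{\omega_1}$ defined by
$$b_d(\alpha)=1\iff\text{only finitely many initial segments of }a_\alpha\text{ belong to }d.$$
In any outer model with $\omega_1=\omega_1^L$ we have $b_d\in L[d]$, and the map $(d,\gamma)\mapsto b_d{\restriction}\gamma$ is $\Delta_1$ over HC.

For $b\in2^{\omega_1}$, let $Q(b)$ consist of the triples $(l,s,K)$, where $l<\omega$, $s\subseteq2^{<l}$, and $K$ is a countable compact subset of $\{a_\alpha:b(\alpha)=1\}$. Put $(l',s',K')\le(l,s,K)$ if $l'\ge l$, $s'\cap2^{<l}=s$, $K'\supseteq K$, and no string in $s'\setminus s$ is an initial segment of a member of $K$.

**Lemma 10.1.** *$Q(b)$ is sweet. Its generic filter is determined by the union $d$ of the sets $s$, and $d$ codes $b$.*

*Proof.* Call two conditions $E_k$-equivalent if they have the same $l$ and $s$, and their sets $K$ have the same initial segments of length $k$. Unions of the sets $K$ witness (S1). They also witness (S2), since $\bigcup_{k\le i\le\omega}K_i$ is compact when $K_i$ and $K_\omega$ have the same initial segments of length $i$.

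For (S3), let $q=(l',s',K')\le p$ and $k$ be given. If $p'$ is $E_{\max(k,l')}$-equivalent to $p$ and has last component $K''$, take $q'=(l',s',K'\cup K'')$.

A condition $(l,s,K)$ lies in the generic filter iff $d\cap2^{<l}=s$ and no string in $d\setminus s$ begins a member of $K$. If $b(\alpha)=1$, we can always add $a_\alpha$ to $K$. If $b(\alpha)=0$, then $a_\alpha$ lies outside the closed set $K$, so we can add arbitrarily long initial segments of $a_\alpha$ to $s$. ∎

Thus $Q(b)$ gives a sweet space, which lies in every $N_v$ containing $b$.

## 11. Frames

**Definition 11.1.** A *frame* $\Phi$ consists of a sweet space $X$, a countable initial set $u$, and a Borel *label* $x_\rho:X\to2^\omega$ for each root $\rho\in u$. For ordinary $j\in u$, put $A_j=X$. If $j\in u$ is a digit child of $\rho$ of kind $(k,e)$, put
$$A_j=\{g\in X:x_\rho(g)(k)=e\}.$$
We require:

- **(F1)** $\Phi\in N_u$;
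- **(F2)** $I_X{\restriction}(X\setminus A_j)\in N_{u\setminus\{j\}}$ for each digit node $j\in u$;
- **(F3)** for each $j\in u$, the set $A_j$ forces in $B(X)$ that some real codes $j$.

We write $\Phi'\le\Phi$ if $X'\le X$, $u'\supseteq u$, and the labels of $\Phi$ are retained. A *morphism* $\pi:\Phi'\to\Phi$ is a morphism $X'\to X$, where $u'\supseteq u$, such that $x'_\rho=x_\rho\circ\pi$ a.e. for all roots $\rho\in u$.

**Lemma 11.2.**

(a) *A descending $\omega$-sequence of frames has a lower bound, whose space is as in Lemma 9.2(a) and whose node set is the union.*

(b) *Keeping its nodes, a frame can be extended by UM, or by the product with any sweet space in $N_\varnothing$.*

(c) *Let $j\notin u$ be a root or a child of a member of $u$. Then $\Phi$ has an extension with node set $u\cup\{j\}$. If $j$ is a root, its label can be any Borel function on $X$.*

(d) *Let $\Phi_1,\Phi_2$ be frames and $\pi_i:X_i\to Y$ morphisms of spaces. Suppose that for each root $\rho\in u_1\cap u_2$ there is a Borel $y_\rho$ on $Y$ with $x^i_\rho=y_\rho\circ\pi_i$ a.e., for $i=1,2$. Then the space of Lemma 9.2(c) carries a frame $\Phi\le\Phi_1$ with node set $u_1\cup u_2$, and the second coordinate map is a morphism $\Phi\to\Phi_2$.*

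*Proof.* In all cases (F1) follows from the last sentence of Lemma 9.2. Condition (F3) persists for old nodes, because morphisms take generic points to generic points. In (a) and (b), condition (F2) follows from the claims about $N$ in Lemma 9.2.

(c) If $j$ is ordinary, or $j$ is a digit node and $X\setminus A_j$ is null, take the product with $Q(j)$. If $A_j$ is null, keep $X$.

In the remaining case, let $X_2$ represent the disjoint sum of $Q(j)$ and the trivial forcing. Amalgamate $X$ and $X_2$ over a two-point space, matching $A_j$ with the summand $Q(j)$. Then (F3) holds for $j$. The complement of $A_j$ is, modulo a null set, the product of $X\setminus A_j$ and the trivial summand. Both restricted ideals lie in $N_u$, so (F2) holds for $j$.

For an old digit node $i$, the space added belongs to $N_{(u\cup\{j\})\setminus\{i\}}$. Hence (F2) persists.

(d) Take the labels of roots in $u_1$ from the first coordinate, and the other labels from the second. For common roots the two choices agree a.e.

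Let $j$ be a digit node and $N=N_{(u_1\cup u_2)\setminus\{j\}}$. Put $C_i=X_i\setminus A_j$ if $j\in u_i$, and $C_i=X_i$ otherwise. Then $I_{X_i}{\restriction}C_i\in N$, by (F2) or (F1) respectively. In the new space the complement of $A_j$ equals $C_1\times C_2$ modulo a null set. So (F2) follows from Lemma 9.2(c). ∎

# IV. The final forcing and its extension

We now attach signs to ordinary nodes. A root with sign $+$ is a genuine code of its label, and a root with sign $-$ is an imitation. The sign of a root will be visible only through its descendants.

## 12. Worlds

**Definition 12.1** (in $V$). A *world* $W$ is a frame together with a sign $+$ or $-$ for each of its ordinary nodes, and a countable set $F_W$ of Borel functions $X\to2^\omega$, called *banned*. We require:

- **(W1)** nodes of height $0$ have sign $+$, and no $+$ node has an ordinary child of sign $+$;
- **(W2), Case 1:** $x_\rho\ne f$ a.e., for each $+$ root $\rho$ and each $f\in F_W$;
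- **(W2), Case 2:** $F_W=\varnothing$. For each $+$ root $\rho$, the label $x_\rho$ is a pair whose first component equals some fixed $a_{\alpha(\rho)}$ a.e., and distinct $+$ roots have distinct ordinals $\alpha(\rho)$.

Here a recursive pairing of reals is fixed. We write $X_W$ and $u_W$ for the space and node set of $W$. Put $W'\le W$ if the frame of $W'$ extends that of $W$, and all signs and banned functions are retained.

Note that $W\in N_{u_W}$. By Lemma 11.2(a), countable descending sequences of worlds have lower bounds.

The forcing $\mathbb P$ consists of the pairs $(W,A)$ with $A\subseteq X_W$ positive. We put $(W',A')\le(W,A)$ if $W'\le W$ and $A'\setminus A$ is null. By Lemma 7.1, $\mathbb P$ is definable in $V$ from $\mathbb T$.

Let $G$ be $\mathbb P$-generic over $V$ and put $M=V[G]$. Say that $W$ *occurs* if $(W,X_W)\in G$. Maximal antichains of $B(X_W)$ stay maximal in extensions of $W$. So each world that occurs has a point $g_W$ which is $B(X_W)$-generic over $V$.

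## 13. Borel reading of names

**Lemma 13.1** (in $V$). *Let $W$ be a world and let $\mathcal O_k$, $k<\omega$, be open dense in $\mathbb P$. There is $W^*\le W$ such that each set $\{A:(W^*,A)\in\mathcal O_k\}$ is dense in $B(X_{W^*})$.*

*Proof.* First consider a single open dense set $\mathcal O$. Build a descending sequence of worlds $W_\xi\le W$ and conditions $(W_{\xi+1},A_\xi)\in\mathcal O$ so that the projections of the sets $A_\xi$ to $B(X_W)$ are pairwise disjoint. This can be continued as long as the projections do not have supremum $1$. By ccc it stops at a countable stage.

We get $W'\le W$ and countably many $A_\xi$ with $(W',A_\xi)\in\mathcal O$, such that every positive subset of $X_W$ has positive intersection with some $A_\xi$.

Repeat this step $\omega$ times, treating each $\mathcal O_k$ infinitely often, and let $W^*$ be the limit given by Lemma 11.2(a). The positive sets of the earlier stages are dense in $B(X_{W^*})$. Each of them has a positive subset $A$ with $(W^*,A)\in\mathcal O_k$. ∎

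**Corollary 13.2.** *In $M$ we have $\omega_1=\omega_1^L$, and every real is $f(g_W)$ for some world $W$ that occurs and some Borel $f$. If $W$ occurs, then the Cohen reals over $V[g_W]$ form a comeager set.*

*Proof.* For the first two claims, apply the lemma to the sets deciding the values of a function on $\omega$, and use the ccc of $B(X_{W^*})$. The last claim follows by density from the UM extension in Lemma 11.2(b). ∎

In forcing statements, a Borel function $f$ on $X_W$ will stand for $f(\dot g_W)$.

## 14. Definability of the genuine labels

Call a node $j$ *present* if $j\in u_W$ and $g_W\in A_j$ for some $W$ that occurs.

**Lemma 14.1** (in $M$). *A node is coded by a real iff it is present. If $d,d'$ are reals and $(b_d,b_{d'})$ passes test $m$, then $b_d,b_{d'}$ are present nodes and $R_m(b_d,b_{d'})$ holds.*

*Proof.* Present nodes are coded by (F3). Suppose that $d=f(g_W)$ codes a node $j$ that is not present. Then $j\in L[g_W]$.

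If $j\notin u_W$, put $N=N_{u_W}$. Otherwise $j$ is a digit node and $g_W\notin A_j$, and we put $N=N_{u_W\setminus\{j\}}$. By (F1) or (F2), the point $g_W$ is generic over $V$ for a forcing in $N$. A subset of $\omega_1$ lying in both $N[g_W]$ and $V$ therefore lies in $N$. So $j\in N$, contrary to Corollary 8.2.

For the second claim, take $W$ with $d,d'\in V[g_W]$. Passing a test implies that all proper initial segments of $b_d$ and $b_{d'}$ lie in $V$.

A $\sigma$-centered forcing adds no new $b\in2^{\omega_1}$ with this property. Indeed, below a condition forcing the contrary, choose $p_\gamma$ deciding $\dot b{\restriction}\gamma$. Uncountably many $p_\gamma$ are pairwise compatible, so their values cohere to a function in $V$. By ccc, some condition forces uncountably many of these $p_\gamma$ into the generic filter, and then $\dot b$ equals that function.

Hence $b_d,b_{d'}\in V$, and Lemma 7.1 applies. ∎

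Let $Z\in M$ be the set of all reals $x_\rho(g_W)$, where $W$ occurs and $\rho$ is a $+$ root of $W$.

**Theorem 14.2** (the definability theorem). *In $M$, the set $Z$ is $\mathbf\Sigma^1_{h+3}$.*

*Proof.* Let $b^*\in2^{\omega_1}$ have as its $\gamma$th $\omega$-block the $L$-least real coding the hereditarily countable set $T_\gamma$. Then $b^*\in N_\varnothing$. By Lemmas 10.1 and 11.2(b) and density, some real $r\in M$ codes $b^*$.

The map $\gamma\mapsto T_\gamma$ is $\Delta_1(r)$ over HC. Hence "$(b_d,b_{d'})$ passes test $m$" is $\Sigma_2(r)$ over HC, that is, $\Sigma^1_3(r)$, uniformly in $m$. This gives $\Sigma^1_3(r)$ formulas $\mathrm{Root}(d)$, $\mathrm{Child}(d,d')$ and $\mathrm{Digit}_{k,e}(d,d')$. By Lemma 14.1 they express the corresponding relations on present nodes.

Let $\mathrm{Plus}_0(d)$ be always true, and put
$$\mathrm{Plus}_{t+1}(d):\iff\forall d'\,\bigl(\mathrm{Child}(d,d')\to\neg\mathrm{Plus}_t(d')\bigr).$$
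Then $\mathrm{Plus}_t$ is $\Pi^1_{t+2}(r)$.

All present ordinary children of a $+$ node have sign $-$. By Lemma 11.2(c) and density, each present $-$ node has a present $+$ child. By induction, if $d$ codes an ordinary node of height $t$, then $\mathrm{Plus}_t(d)$ holds iff that node has sign $+$.

Again by density, each present root $\rho$ acquires digit children of every kind in the worlds that occur. Such a child of kind $(k,e)$ is present iff $x_\rho(g_W)(k)=e$. Therefore
$$x\in Z\iff\exists d\,\bigl(\mathrm{Root}(d)\wedge\mathrm{Plus}_h(d)\wedge\forall k\,\exists d'\,\mathrm{Digit}_{k,x(k)}(d,d')\bigr).$$
This is a $\Sigma^1_{h+3}(r)$ formula. ∎

# V. Concealing the signs

We show that a $\Pi^1_{t+2}$ statement does not depend on the signs above height $t$, or on the banned functions. We then set up amalgamation over a Cohen real. **The universe is again $V$.**

## 15. The transfer theorem

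**Definition 15.1.** Let $t\le h$. A *$t$-morphism* $\pi:W'\to W$ is a morphism of the underlying frames such that:

- the ordinary nodes of $W$ of height $<t$ have the same sign in $W'$;
- the $+$ nodes of $W$ of height $t$ have sign $+$ in $W'$.

**Theorem 15.2** (the transfer theorem). *Let $\pi:W'\to W$ be a $t$-morphism, $\theta$ a $\Pi^1_{t+2}$ formula, and $f$ a finite tuple of Borel functions on $X_W$. If $(W,A)\Vdash\theta(f)$, then $(W',\pi^{-1}A)\Vdash\theta(f\circ\pi)$.*

*Proof.* We use induction on $t$, for all worlds at once.

Let $t=0$. By Shoenfield absoluteness, $(W,A)$ forces $\theta(f)$ iff $A$ forces it in $B(X_W)$, and likewise for $W'$. The result follows because $\pi$ takes generic points to generic points.

Let $t\ge1$, and write $\theta$ as $\forall y\,\neg\theta'$, where $\theta'$ is $\Pi^1_{t+1}$. Suppose that the conclusion fails. By Corollary 13.2 there are $(W'',A'')\le(W',\pi^{-1}A)$ and a Borel $f''$ such that
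$$(W'',A'')\Vdash\theta'(f\circ\pi,f'').$$
The lift of $\pi$ is a $t$-morphism $W''\to W$.

Apply Lemma 11.2(d) to the frames of $W$ and $W''$, with $Y=X_W$, $\pi_1$ the identity, and $\pi_2=\pi$. We get a frame on $X_W\times X_{W''}$, with node set $u_{W''}$, which extends the frame of $W$. Make it into a world $W^*$ as follows.

- Nodes of $W$ keep their signs in $W$, and $F_{W^*}=F_W$.
- Other ordinary nodes of height $<t$ keep their signs in $W''$.
- Other ordinary nodes of height $\ge t$ get the sign $-$.

We check (W1). Only a new $+$ node $j$ could violate it. Its height is $<t$, so its parent has height $\le t$. If the parent had sign $+$ in $W^*$, then it would have sign $+$ in $W''$, by the definition of $W^*$ and Definition 15.1. This is impossible, since $j$ has sign $+$ in $W''$.

New roots have height $h\ge t$, so they have sign $-$, and (W2) holds. Thus $W^*\le W$.

The signs of $W^*$ and $W''$ agree at all heights $<t$. So the second coordinate map is a $(t-1)$-morphism $W^*\to W''$. Moreover, $g_1=\pi(g_2)$ a.e. in $X_{W^*}$. By the inductive hypothesis, the condition $(W^*,X_W\times A'')$ forces $\exists y\,\theta'(f,y)$. It extends $(W,A)$, a contradiction. ∎

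## 16. Cohen names

Fix a world $W$. Let $Y=X_W\times2^\omega$, with the ideal of all Borel $C$ such that $\{g:C_g\text{ is nonmeager}\}$ is null. A real $c$ is Cohen over $V[g_W]$ iff $(g_W,c)$ avoids all null sets of $Y$.

A *Cohen pair* is a pair $(W_1,c)$, where $W_1\le W$ and $c:X_{W_1}\to2^\omega$ is Borel, such that $g\mapsto(g{\restriction}\delta_W,c(g))$ is a morphism $X_{W_1}\to Y$. Here $X_W=2^{\delta_W}$. In this section $\operatorname{pr}$ denotes the projection to $B(Y)$.

**Lemma 16.1.** *Suppose that $W_1\le W$ and that $(W_1,A)$ forces $c$ to be Cohen over $V[\dot g_W]$. Then there are $(W_1',A')\le(W_1,A)$ and $c'$ such that $(W_1',c')$ is a Cohen pair and $c'=c$ on $A'$.*

*Proof.* Let $W_1'$ be the product of $W_1$ with Cohen forcing, and let $z$ be the new real. Put $A'=A\times\{z:z(0)=0\}$. Let $c'=c$ on $A'$, and $c'=\langle z(k+1)\rangle_{k<\omega}$ elsewhere.

Then $c'$ is forced to be Cohen over $V[\dot g_W]$, so null sets of $Y$ have null preimages. Positive sets have positive preimages already in the part where $z(0)=1$. ∎

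Now let $\varphi(c)$ be a formula $\exists y\,\theta(c,y)$, where $\theta$ is projective and its parameters are Borel functions on $X_W$. A *witness* for $\varphi$ is a tuple $(W_1,c,A,f)$ such that $(W_1,c)$ is a Cohen pair and $(W_1,A)\Vdash\theta(c,f)$. Let $C_\varphi\subseteq Y$ be a Borel set representing the supremum of $\operatorname{pr}(A)$ over all witnesses.

**Lemma 16.2.** *The condition $(W,X_W)$ forces: if $c$ is Cohen over $V[\dot g_W]$ and $\varphi(c)$ holds, then $(\dot g_W,c)\in C_\varphi$.*

*Proof.* Otherwise Corollary 13.2 and Lemma 16.1 give a witness $(W_1,c,A,f)$ such that $(W_1,A)$ forces $(\dot g_W,c)\notin C_\varphi$. But $\operatorname{pr}(A)\le C_\varphi$ by definition. ∎

**Lemma 16.3** (the gluing lemma). *Let $(W_1,c_1)$ be a Cohen pair, $A_1\subseteq X_{W_1}$, and $\operatorname{pr}(A_1)\wedge C_\varphi\ne0$. Then there are a witness $(W_2,c_2,A_2,f)$ for $\varphi$ and a frame $\Phi$ on $X_{W_1}\times X_{W_2}$ such that:*

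(a) *$u_{W_1}\cap u_{W_2}=u_W$, and $\Phi$ has node set $u_{W_1}\cup u_{W_2}$;*

(b) *$\Phi$ extends the frame of $W_1$, and the second coordinate map is a morphism to the frame of $W_2$;*

(c) *$A_1\times A_2$ is positive, and the two copies of $(g_W,c)$ agree a.e.*

*Proof.* Some witness has a projection compatible with $\operatorname{pr}(A_1)$. Let the Borel set $C$ represent this projection. Consider the statement

> there is a witness for $\varphi$ with node set $u$ and projection $C$.

Its parameters are $\mathbb T$, $W$ and some Borel codes, all of which lie in $N_{u_W}$. By Lemma 8.1 we can choose the witness so that $u_{W_1}\cap u_{W_2}=u_W$. The labels of the common roots are functions on $X_W$, and hence on $Y$. Now apply Lemma 11.2(d) over $Y$. ∎

# VI. Proofs of the main theorems

Both proofs put signs on the frame given by the gluing lemma. The first keeps all signs and drops the new bans. The second turns the copied roots into imitations.

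## 17. Proof of the first main theorem

We are in Case 1, so $h=n-3$. By Theorem 14.2, $Z$ is $\mathbf\Sigma^1_n$ in $M$.

**Lemma 17.1.** *$Z$ is a Bernstein set in $M$.*

*Proof.* Let a perfect set $K$ be given by a Borel function on $X_W$. We may assume that all values of this function are perfect trees. Extend $W$ by two Cohen reals, and let $y_0,y_1$ name their images under the canonical homeomorphism $2^\omega\to K$.

These reals are forced to be distinct and to lie outside $V[\dot g_W]$. So they differ a.e. from each other and from all labels and banned functions of $W$. We may therefore ban $y_0$ and add a new $+$ root with label $y_1$.

The resulting world forces $y_1\in K\cap Z$. By (W2) it also forces $y_0\in K\setminus Z$. The lemma follows by density. ∎

**Lemma 17.2.** *$\mathrm{BP}(\mathbf\Delta^1_n)$ holds in $M$.*

*Proof.* Let $(W,A)\in G$ force that two $\Sigma^1_n$ formulas $\varphi=\exists y\,\theta$ and $\psi=\exists y\,\eta$, with parameters given on $X_W$, define complementary sets. The formulas $\theta,\eta$ are $\Pi^1_{h+2}$. We claim that
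$$C_\varphi\cap C_\psi\cap(A\times2^\omega)\ \text{ is null in }Y.$$

Otherwise there is a witness $(W_1,c_1,A_1,f_1)$ for $\varphi$ with $A_1\subseteq A$ and $\operatorname{pr}(A_1)\wedge C_\psi\ne0$. Apply Lemma 16.3 to $\psi$, obtaining $(W_2,c_2,A_2,f_2)$ and $\Phi$. Give each node of $\Phi$ its sign in $W_1$ or $W_2$; these agree on $u_W$. Ban only the functions in $F_W$.

Condition (W1) holds because each parent–child pair lies within $W_1$ or within $W_2$. Condition (W2) holds because both worlds ban every function in $F_W$. We obtain a world $W_3\le W$.

Both coordinate maps are $h$-morphisms. By Theorem 15.2, the condition $(W_3,A_1\times A_2)$ forces $\varphi(c_1)\wedge\psi(c_1)$. It extends $(W,A)$, a contradiction. This proves the claim.

Now let $c\in M$ be Cohen over $V[g_W]$. If $\varphi(c)$ holds, then $(g_W,c)\in C_\varphi$ by Lemma 16.2. If it fails, then $\psi(c)$ holds, so $(g_W,c)\in C_\psi$, and $(g_W,c)\notin C_\varphi$ by the claim. Thus the set defined by $\varphi$ agrees with a Borel set on the Cohen reals over $V[g_W]$. These are comeager by Corollary 13.2. ∎

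∎ (Theorem 1.1)

## 18. Proof of the second main theorem

We are in Case 2, so $h=n-2\ge1$. By Theorem 14.2, $Z$ is $\mathbf\Sigma^1_{n+1}$ in $M$.

**Lemma 18.1.** *In $M$ there is a good $\mathbf\Delta^1_{n+1}$ wellordering of the reals.*

*Proof.* Let $W$ be a world, $\alpha$ an ordinal not yet used by its $+$ roots, and $y$ a Borel function on $X_W$. By Lemma 11.2(c) we can add a $+$ root with label $\langle a_\alpha,y\rangle$. By density and (W2), for each $\alpha<\omega_1$ there is exactly one real $y_\alpha$ with $\langle a_\alpha,y_\alpha\rangle\in Z$, and every real is some $y_\alpha$.

By countable choice, "$z$ codes a sequence of the form $\langle y_\alpha\rangle_{\alpha<\gamma}$, $\gamma<\omega_1$" is a $\mathbf\Sigma^1_{n+1}$ statement. Order the reals by their first occurrence in $\langle y_\alpha\rangle_{\alpha<\omega_1}$. The order, the relation "$z$ enumerates the predecessors of $y$", and their negations can all be read off a sufficiently long sequence of this form. So they are $\mathbf\Sigma^1_{n+1}$. ∎

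**Lemma 18.2.** *$\mathrm{BP}(\mathbf\Sigma^1_n)$ holds in $M$.*

*Proof.* Let $W$ occur, and let $\varphi=\exists y\,\theta$ be a $\Sigma^1_n$ formula with parameters given on $X_W$. The formula $\theta$ is $\Pi^1_{h+1}$. By Corollary 13.2 it suffices to prove, for $c$ Cohen over $V[g_W]$, that
$$\varphi(c)\iff(g_W,c)\in C_\varphi.$$
The implication from left to right is Lemma 16.2.

Suppose that the converse fails. By Lemma 16.1 there are a Cohen pair $(W_1,c_1)$ and a condition $(W_1,A_1)$ forcing both $(\dot g_W,c_1)\in C_\varphi$ and $\neg\varphi(c_1)$. Then $0\ne\operatorname{pr}(A_1)\le C_\varphi$.

Apply Lemma 16.3, obtaining $(W_2,c_2,A_2,f)$ and $\Phi$. Give each node its sign in $W_1$ or $W_2$, **except that all roots in $u_{W_2}\setminus u_W$ get the sign $-$**. As $h\ge1$, this preserves (W1). The only $+$ roots are those of $W_1$, so (W2) holds. We obtain a world $W_3\le W_1$.

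The second coordinate map preserves all signs at heights $<h$, so it is an $(h-1)$-morphism $W_3\to W_2$. By Theorem 15.2, the condition $(W_3,A_1\times A_2)$ forces $\theta(c_1,f)$, and hence $\varphi(c_1)$. It extends $(W_1,A_1)$, a contradiction. ∎

∎ (Theorem 1.2)

# VII. Final remarks and questions

## 19. Why two signs?

Suppose that the copied roots in Lemma 18.2 kept the sign $+$. Then $W_1$ and $W_2$ could attach different reals to the same ordinal $\alpha$, and the enumeration in Lemma 18.1 would be lost. Changing the sign prevents this.

The price is one projective level. The formula $\mathrm{Plus}_h$ is $\Pi^1_{h+2}$ and detects the change, whereas by Theorem 15.2 no $\Pi^1_{h+1}$ formula does. In Lemma 17.2 both witnesses are used only to refute a forced statement. There the signs can be kept, and that level is regained. This accounts for the two values of $h$.

## 20. Questions

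The counterexamples in both models are defined from one real parameter, the code $r$ of the tests.

**Problem 20.1.** Can the Bernstein set of Theorem 1.1 and the wellordering of Theorem 1.2 be made lightface, still without large cardinals?

**Problem 20.2.** From an inaccessible cardinal, is it consistent for each $n\ge4$ that all $\mathbf\Delta^1_n$ sets are Lebesgue measurable while some $\mathbf\Sigma^1_n$ set is a Bernstein set?

**Problem 20.3.** Can the conclusion of Theorem 1.1 be combined with $2^{\aleph_0}>\aleph_1$, relative to ZFC alone?
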